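\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{A Restricted-Memory Level Method for Smooth Convex Optimization\\ in Polynomial Time and Subquadratic Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Cutting-plane methods solve an $n$-dimensional black-box convex programming (CP) problem in time polynomial in $n$ and $\log(1/\epsilon)$, but they store about $n^2$ numbers. Gradient methods and restricted-memory level methods store $O(n)$ numbers, but their cost grows like a power of $1/\epsilon$ or of a condition number. We show that polynomial time does not require quadratic memory when the objective has a Lipschitz continuous Hessian. Our randomized compressed level (CL) method runs in time polynomial in $n$ and $L=\log(nM/\epsilon)$ and uses $O(n^{5/3}L^5)$ bits, where $M$ bounds the smoothness constants. No strong convexity, self-concordance or algebraic structure is assumed. The method replaces a bundle of $2d$ cuts by about $\sqrt d$ vectors, from which the oracle can regenerate comparable information. Its analysis rests on a new concentration inequality for the Hessian of a convex function along a random low-dimensional subspace.
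\end{abstract}

\section{Introduction}

We study the CP problem
\begin{equation}\label{cp}
f^*:=\min_{x\in X}f(x),\qquad X:=\{x\in\R^n:\|x\|\le1\},
\end{equation}
where $f$ is convex and twice differentiable on $2X$ and, for some $M\ge1$,
\begin{equation}\label{smooth}
|f(x)|,\ \|\nabla f(x)\|,\ \|\nabla^2f(x)\|\le M,\qquad
\|\nabla^2f(x)-\nabla^2f(y)\|\le M\|x-y\|\qquad\forall x,y\in2X.
\end{equation}
Given $\epsilon\in(0,1/2]$, we seek an $\epsilon$-solution, that is, a point $\bar x\in X$ with $f(\bar x)-f^*\le\epsilon$. Put
\[
L:=\lceil\log_2(nM/\epsilon)\rceil .
\]
The function is available only through a deterministic first-order oracle, which reports $f(x)$ and $\nabla f(x)$ to $O(L)$ binary digits. A method is \emph{polynomial} if its oracle calls and bit operations are bounded by a polynomial in $n$ and $L$. Its \emph{memory} is the total number of bits that it holds at any time, including any random bits that it wishes to reuse.

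The ellipsoid method and its successors \cite{NY,GLS,Vai} are polynomial. They keep a matrix of order $n$, or a bundle of at least $n$ cuts, and so need $\Omega(n^2)$ memory. The growth of the bundle is also the main drawback of the level method of Lemar\'echal, Nemirovskii and Nesterov \cite{LNN}, and it led to the restricted-memory variants of Kiwiel \cite{Kiw} and of Ben-Tal and Nemirovski \cite{BN}. Lan \cite{Lan} proved that one or two stored cuts suffice to attain the optimal dimension-independent complexity for smooth, weakly smooth and nonsmooth problems simultaneously. Level methods have since been adapted to unknown growth conditions \cite{JTZ} and to mismatched norms \cite{MG}. None of these level-method bounds is polynomial in the above sense, since each involves a power of $1/\epsilon$ or of a condition number.

Whether memory can be restricted without losing polynomiality is part of an open problem of Woodworth and Srebro \cite{WS}, posed for Lipschitz convex functions. Most of the progress has been on lower bounds. Marsden, Sharan, Sidford and Valiant \cite{MSSV} showed that $n^{1.25-\delta}$ bits force a superlinear number of oracle calls. This was extended to $n^{2-\delta}$ bits by Blanchard, Zhang and Jaillet \cite{BZJ1} for deterministic methods, and by Chen and Peng \cite{CP} for randomized methods at quasi-polynomially small $\epsilon$. For the related feasibility problem with a separation oracle, Blanchard \cite{Bla} proved that a deterministic method with $n^{2-\delta}$ bits needs a power of $1/\epsilon$ calls, over a wide range of $\epsilon$.

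The closest upper bound that we know is the recursive cutting-plane method of \cite{BZJ2}. It uses $O(n^2L/p)$ bits and $O(nL/p)^p$ calls, so in its polynomial range it saves only a constant factor of memory. For linear systems, and hence for unconstrained quadratic objectives, Liu, Nguyen and Yang \cite{LNY} obtain polynomial time in nearly linear space by modular arithmetic.

This paper makes three contributions. Firstly, we present the compressed level (CL) method. It is polynomial and solves \eqref{cp}--\eqref{smooth} with
\[
O(n^{5/3}L^5)\ \text{ bits of memory}
\]
(Theorem~\ref{main}). We are not aware of an earlier polynomial method for this class with memory $n^{2-\Omega(1)}L^{O(1)}$. Since $M$ enters only through its logarithm, \eqref{smooth} does not simplify the geometry of the problem. Indeed, every $1$-Lipschitz convex function on $\R^n$ that vanishes at $0$ is within $\epsilon$ of one satisfying \eqref{smooth} with $M=(n/\epsilon)^{O(1)}$. The level sets may therefore resemble arbitrary convex bodies, and the Hessian at a single point need say nothing about their shape.

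Secondly, we introduce a way to compress a bundle. When $2d$ cuts show that the level set is thin in many directions, we discard them and store an affine subspace of dimension about $\sqrt d$. An average of Hessians over this subspace detects $d/2$ thin directions. This average is never stored. Its entries are recomputed from the oracle when needed.

Thirdly, we prove the inequality that makes the compression possible (Proposition~\ref{conc}). In a suitable position, the mean Hessian of a convex function of $d$ Gaussian variables is well approximated by its mean over a random subspace of dimension about $\sqrt d$. The corresponding statement for general positive semidefinite matrix fields is false.

The result has limits. It does not settle the problem of \cite{WS} for nonsmooth black-box functions, because we compute Hessians by finite differences. It does not reach linear memory. The degree of the polynomial is large, and we make no claim of practical efficiency.

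Section~\ref{sec-CL} presents the CL method and derives its complexity from the properties of the compression procedure. These properties are proved in Section~\ref{sec-comp}. Section~\ref{sec-minimax} treats minimax problems, Section~\ref{sec-end} concludes, and the Appendix deals with rounding errors.

\section{The compressed level method}\label{sec-CL}

We assume that $n$ exceeds a large absolute constant and that $L\le n$. Otherwise the finite-precision ellipsoid method \cite{GLS}, which uses $O(n^4L)$ bits, already meets our bound. Thus ``polynomial'' means $n^{O(1)}$. A \emph{number} occupies $O(L)$ bits, and all implied constants are absolute. Rounding errors are ignored until the Appendix. We write $A[x]:=x^TAx$ and fix
\begin{equation}\label{par}
D:=n^{24},\qquad d:=\lceil n^{2/3}\rceil,\qquad k:=\lceil C_1\sqrt d\,L^3\rceil,
\end{equation}
where $C_1$ is a sufficiently large constant.

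\subsection{Level sets, valid forms and frames}

We remove the constraint by a penalty. Let
\[
\varphi(x):=f(x)+3M(4M/\epsilon)^3(\|x\|^2-1)_+^3,\qquad
\varphi^*:=\min_{2X}\varphi,\qquad K(l):=\{x\in2X:\varphi(x)\le l\}.
\]
The function $\varphi$ is convex and satisfies \eqref{smooth} with the constant $2^{O(L)}$. Moreover $-M\le\varphi^*\le f^*$ and
\[
X\subseteq K(2M)\subseteq\bigl(1+\epsilon/(4M)\bigr)X .
\]
Hence, if $\varphi(y)\le\varphi^*+\epsilon/2$, the projection of $y$ onto $X$ is a $(3\epsilon/4)$-solution of \eqref{cp}.

We use only levels $l\in[\varphi^*+\epsilon/4,\,2M]$. Contracting $X$ towards a minimizer of $\varphi$ shows that $K=K(l)$ then contains a ball of radius $\epsilon/(12M)$.

A positive semidefinite form $A$ is called \emph{valid} for $K$ if
\[
A[x-x']\le D^2\qquad\forall x,x'\in K.
\]
A valid form remains valid when the level decreases, and it satisfies $\|A\|\le(6MD/\epsilon)^2$. The form $4I$ is always valid.

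Given a point $a$ and a positive definite matrix with Cholesky factorization $P=U^TU$, the \emph{frame} $(a,P)$ is the coordinate system $x\mapsto U(x-a)$. When we work in a frame, norms, gradients and eigenvalues refer to these coordinates, and $B$ denotes the unit ball. The frame is \emph{admissible} for $K$ if $B\subseteq K$ and $P$ is a sum of at most $n^2$ valid forms, one of which is $4I$. In that case
\begin{equation}\label{adm}
B\subseteq K\subseteq nD\,B\ \text{ in the frame},\qquad
4I\preceq P\preceq2^{O(L)}I\ \text{ in the original coordinates}.
\end{equation}

We cannot afford to store $P$ or $U$. The first lemma shows that it is enough to be able to recompute the entries of $P$. Modular arithmetic is used for the same purpose in \cite{LNY}.

\begin{lemma}\label{linalg}
Let $4I\preceq P\preceq2^{O(L)}I$ have $O(L)$-bit dyadic entries, supplied on request by a deterministic subroutine. Then any entry of $U$ or $U^{-1}$ can be computed to $O(L)$ digits with polynomially many operations and requests, and with $O(nL)$ further bits. Consequently, points and gradients can be converted to and from the frame within the same bounds.
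\end{lemma}

\begin{proof}
Let $\Delta_j$ be the $j$-th leading principal minor of $P$, with $\Delta_0=1$, and let $[j]=\{1,\dots,j\}$. For $i\le j$,
\[
U_{ij}=\frac{\det P_{[i],\,[i-1]\cup\{j\}}}{\sqrt{\Delta_{i-1}\Delta_i}},\qquad
(U^{-1})_{ij}=\frac{(-1)^{i+j}\det P_{[j-1],\,[j]\setminus\{i\}}}{\sqrt{\Delta_{j-1}\Delta_j}} .
\]
After $P$ is scaled to an integer matrix, each minor has $O(nL)$ bits. We recover it exactly by incremental Chinese remaindering from its residues modulo $O(nL)$ primes of $O(\log n)$ bits.

Each residue is found by the division-free recursion of Berkowitz \cite{Ber}. This recursion obtains the characteristic polynomial of
$\left(\begin{smallmatrix}Z&s\\ r^T&\alpha\end{smallmatrix}\right)$
from that of $Z$ by a truncated convolution with $(1,-\alpha,-r^Ts,-r^TZs,\dots)$. It needs only repeated matrix--vector products, and so it holds $O(n)$ residues at a time.
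\end{proof}

The function $\varphi$ may be very steep in the frame, so we mostly work with the gauge of $K$ instead. In an admissible frame, define
\begin{equation}\label{gauge}
\gamma(x):=\inf\{t>0:x\in tK\},\qquad p(x):=\bigl(1+\gamma(x)^4\bigr)^{1/4}.
\end{equation}
As functions of the original variable, $\gamma$ and $p$ depend on $(l,a)$ but not on $P$.

\begin{lemma}\label{lem-gauge}
In an admissible frame, $\gamma$ and $p$ are convex and $1$-Lipschitz, and
\begin{equation}\label{euler}
\gamma(x)\le p(x)\le1+\ip{\nabla p(x)}{x},\qquad
\ip{\nabla p(x)}{x'}\le1\quad\forall x\in\R^n,\ x'\in K.
\end{equation}
The Hessian of $p$ is bounded and Lipschitz continuous on $\R^n$, with constants $2^{O(L)}$. In the original coordinates, the values and gradients of $\gamma$ and $p$, and any entry of $\nabla^2p$, can be computed from $(l,a)$ and the oracle in polynomial time with $O(n)$ numbers.
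\end{lemma}

\begin{proof}
Every $\xi\in\partial\gamma(x)$ satisfies $\ip{\xi}{x}=\gamma(x)$ and $\ip{\xi}{x'}\le1$ for $x'\in K$. In particular $\|\xi\|\le1$. Since $\nabla p=(\gamma/p)^3\nabla\gamma$ and $p-\gamma^4/p^3=p^{-3}\le1$, the first assertions follow.

Now use the original coordinates. By \eqref{adm}, $K$ contains a ball of radius $2^{-O(L)}$ about $a$. So $a$ is a convex combination of a point of $K$ and a minimizer of $\varphi$, the latter with weight $2^{-O(L)}$. Therefore, for $y\in\partial K$,
\[
\ip{\nabla\varphi(y)}{y-a}\ge l-\varphi(a)\ge2^{-O(L)}.
\]
Differentiate the identity $\varphi\bigl(a+(x-a)/\gamma(x)\bigr)=l$ twice. It follows that $\nabla^2\gamma$ is bounded and Lipschitz on $\{1\le\|x-a\|\le2\}$, with constants $2^{O(L)}$. Homogeneity of $\gamma$ gives the bounds for $\nabla^2p$, the fourth power removing the singularity at $a$. Finally, $\gamma$ is evaluated by bisection along a ray, and the derivatives by finite differences.
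\end{proof}

\subsection{The CL algorithm and its main properties}

The method uses three subroutines, which we specify here and analyze later. Their memory bounds do not include the description of the frame. The first subroutine improves the objective value.

\begin{lemma}[Descent]\label{descent}
Given an admissible frame in which $2B\subseteq K(l)$, one can find a point $y$ with $\varphi(y)\le(l+\varphi^*)/2$ in polynomial time with $O(n)$ numbers.
\end{lemma}

The second subroutine finds either a better center or a direction in which $K$ is thin.

\begin{lemma}[Rounding]\label{round}
Given an admissible frame, one can find, in polynomial time with $O(n)$ numbers, either a point $a^+$ with $a^++2B\subseteq K$, or a unit vector $\xi$ with $|\ip{\xi}{x-x'}|\le n^3$ for all $x,x'\in K$.
\end{lemma}

In the second case, the rank-one form $D^2n^{-6}\xi\xi^T$ is valid. We call it a \emph{cut} and store it as a vector in the original coordinates.

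The third subroutine is the main new ingredient. We call a subspace $V$ \emph{short} if, in the frame under consideration,
\begin{equation}\label{short}
\|v\|\le n^7\qquad\forall v\in V\cap(K-K).
\end{equation}

\begin{theorem}[Compression]\label{compress}
Let an admissible frame and an orthonormal basis of a short subspace of dimension $d$ be given. In polynomial time and with $O((d+k)n)$ numbers, one can produce a random \emph{record} of $O(kn)$ numbers. It defines a positive semidefinite form $A$ with the following properties.
\begin{itemize}
\item[a)] Any entry of $A$ in the original coordinates can be computed deterministically, from the record and the oracle alone, in polynomial time with $O(n+k)$ further numbers.
\item[b)] With probability at least $1-2n^{-2}$, the form $A$ is valid.
\item[c)] With probability at least $1/3$, at least $d/2$ eigenvalues of $A$ in the frame are at least $1$.
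\end{itemize}
\end{theorem}

The state of the method is a triple $(l,a,S)$ such that $(a,S)$ is admissible for $K(l)$ and $2B\subseteq K(l)$ in this frame. The matrix $S$ is represented by a list of cuts and records. The following procedure lowers the level and then restores this state.

\medskip
\noindent{\bf The CL gap reduction procedure:} $(l^+,a^+,S^+)=\mathcal G_{CL}(l,a,S)$
\begin{itemize}
\item[0)] \emph{Update upper bound:} compute $y$ by Lemma~\ref{descent}. If $l-\varphi(y)\le\epsilon/2$, {\bf stop} the method and output the projection of $y$ onto $X$.
\item[1)] \emph{Update level and center:} set $l\leftarrow(l+\varphi(y))/2$ and $a\leftarrow(a+y)/2$. Start an empty bundle, and let $Q$ denote the sum of its cuts.
\item[2)] \emph{Round:} apply Lemma~\ref{round} to $K(l)$ in the frame $(a,S+Q)$. If it yields a point $a^+$, {\bf return} $(l,a^+,S+Q)$.
\item[3)] \emph{Update bundle:} otherwise add the new cut to the bundle. If the bundle has fewer than $2d$ cuts, go to step 2.
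\item[4)] \emph{Compress bundle:} in the frame $(a,S)$, let $V$ be spanned by $d$ leading eigenvectors of $Q$, and obtain $A$ from Theorem~\ref{compress}. Set $S\leftarrow S+A$, empty the bundle, and go to step 2.
\end{itemize}

Two features of this procedure deserve comment. Firstly, by Theorem~\ref{compress}.a), reading a record does not involve the frame in which it was created. Records therefore do not refer to one another, and the cost of computing an entry of $S$ is additive over the list. Secondly, $S$ never decreases, so emptying the bundle cannot destroy the inclusion $B\subseteq K$.

\begin{lemma}\label{obs}
Suppose that all forms produced in step 4 are valid and that $S+Q$ never has more than $n^2$ summands. Then the following statements hold.
\begin{itemize}
\item[a)] If the method stops in step 0, its output is an $\epsilon$-solution. Otherwise
$\epsilon/4\le l^+-\varphi^*\le\frac34(l-\varphi^*)$.
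\item[b)] The frames in steps 2 and 4 are admissible, and the returned triple is again a state.
\item[c)] The subspace $V$ in step 4 is short.
\end{itemize}
\end{lemma}

\noindent{\bf The CL method:}
\begin{itemize}
\item[0)] Set $(l,a,S)=(2M,0,4I)$.
\item[1)] Replace $(l,a,S)$ by $\mathcal G_{CL}(l,a,S)$, and repeat until the procedure stops the method.
\end{itemize}

We refer to each call of $\mathcal G_{CL}$ as a \emph{phase}.

\begin{theorem}\label{main}
Let $f$ satisfy \eqref{smooth}. With probability at least $2/3$, the CL method finds an $\epsilon$-solution of \eqref{cp} using $(nL)^{O(1)}$ oracle calls and bit operations and $O(n^{5/3}L^5)$ bits of memory.
\end{theorem}

\begin{proof}
The initial triple is a state, since $X\subseteq K(2M)$. By \eqref{adm}, there is a constant $C_2$ such that $0\le\log_2\det S\le C_2nL$ in every admissible frame. Put $N_0:=\lceil2C_2nL/d\rceil$, and follow the method until it stops, produces an invalid form, or completes $6N_0$ compressions.

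During this period Lemma~\ref{obs} applies by induction. Indeed, part a) allows only $O(L)$ phases, and each phase leaves fewer than $2d$ cuts in $S$. So the number of summands is $O(N_0+dL)\le n^2$.

Call a compression \emph{successful} if the event in Theorem~\ref{compress}.c) occurs. A successful compression multiplies $\det S$ by at least $2^{d/2}$. Hence there are at most $N_0$ of them while all forms are valid. Given the past, each compression is successful with probability at least $1/3$. By Azuma's inequality, the probability of completing $6N_0$ compressions with only valid forms is $e^{-\Omega(N_0)}$. The probability of meeting an invalid form is at most $12N_0n^{-2}$. Since $N_0=\Omega(n^{1/3})$ and $N_0=O(n^{4/3})$, these two probabilities sum to less than $1/3$. In the remaining event the method stops with an $\epsilon$-solution.

The list describing $S$ holds $O(dL)$ cuts and $O(N_0)$ records. It occupies
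\[
O\Bigl(\bigl(dL\cdot n+\tfrac{nL}{d}\cdot kn\bigr)L\Bigr)
=O\bigl(dnL^2+n^2L^5/\sqrt d\bigr)=O(n^{5/3}L^5)
\]
bits. The bundle and the subroutines need $O((d+k)n)$ further numbers. This includes the computation of $V$ from the $2d\times2d$ Gram matrix of the bundle.

Every entry of $S+Q$ is computable in polynomial time. By Lemma~\ref{linalg}, so is every change of coordinates. There are polynomially many subroutine calls, and the time bound follows.
\end{proof}

A run that exceeds these bounds can be aborted. Keeping the best output of $O(\log(1/\delta))$ runs reduces the failure probability to $\delta$.

\subsection{Analysis of the gap reduction procedure}

We now prove Lemmas~\ref{descent}, \ref{round} and \ref{obs}. The first proof is the classical relaxation argument. The second combines the cross-polytope test from shallow-cut rounding \cite{GLS} with a subgradient scheme, in the spirit of rescaling algorithms \cite{DVZ}.

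\begin{proof}[Proof of Lemma~\ref{descent}]
Let $x^*$ minimize $\varphi$. In the frame, the set $K':=K((l+\varphi^*)/2)$ contains $x^*/2+B$. Start at $y_0=0$ and set $y_{t+1}=y_t-g_t/\|g_t\|$. Here $g_t$ is the gradient of $\varphi$ if $y_t$ lies in $\frac32X$, and the gradient of the original Euclidean norm otherwise. If $g_t=0$, then $y_t$ is a minimizer and we return it.

If $y_t\notin K'$, then $g_t$ separates $y_t$ from $K'$, so $\ip{g_t}{y_t-x^*/2}\ge\|g_t\|$. Hence
\[
\|y_{t+1}-x^*/2\|^2\le\|y_t-x^*/2\|^2-1 .
\]
By \eqref{adm}, one of the first $(nD)^2$ iterates lies in $K'$. We return the best iterate that lies in $\frac32X$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{round}]
Let $e_1,\dots,e_{2n}$ be the coordinate vectors and their negatives, and let $r=2\sqrt n$. Starting at $c_0=0$, perform $T=16n^4D^2$ steps
\[
\xi_{j,t}\in\partial\gamma(c_t+re_j),\qquad g_t=\sum_j\xi_{j,t},\qquad c_{t+1}=c_t-\frac{g_t}{8n^2}.
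\]
If $\sum_j\gamma(c_t+re_j)\le1$ for some $t$, then $K$ contains all the points $c_t+re_j$. It then contains $c_t+2B$, and we return $a^+=c_t$.

Otherwise, for every $t$,
\begin{equation}\label{r1}
1<\sum_j\gamma(c_t+re_j)=\ip{g_t}{c_t}+r\sum_j\ip{\xi_{j,t}}{e_j}.
\end{equation}
Since $\|g_t\|\le2n$, expanding $\|c_{t+1}-x\|^2$ and summing gives
\begin{equation}\label{r2}
\frac1T\sum_t\ip{g_t}{c_t-x}\le\frac{4n^2(nD)^2}{T}+\frac14=\frac12\qquad\forall x\in K.
\end{equation}
Let $\bar\xi_j$ be the average of $\xi_{j,t}$ over $t$, and let $m=\max_j\|\bar\xi_j\|$. By \eqref{r1} and \eqref{r2},
\[
\sum_j\ip{\bar\xi_j}{x}>\frac12-2nrm\qquad\forall x\in K.
\]
Taking $x=0$ gives $m>1/(4nr)$. Each term of the sum is at most $1$ on $K$, so each term varies over $K$ by at most $2n+2nrm$. If $\|\bar\xi_j\|=m$, the unit vector $\xi=\bar\xi_j/m$ therefore varies by at most $8n^2r+2nr\le n^3$.

The iteration is deterministic, so we can compute the vectors $\bar\xi_j$ one at a time by running it again.
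\end{proof}

\begin{proof}[Proof of Lemma~\ref{obs}]
Lemma~\ref{descent} gives $\varphi(y)-\varphi^*\le l-\varphi(y)$, which implies part a). For part b), convexity gives $K(l^+)\supseteq(K(l)+y)/2$. So $B\subseteq K(l^+)$ in the frame $(a,S)$ obtained in step 1. Adding a positive semidefinite form to $S$ only shrinks the unit ball, so this inclusion persists. The last claim of b) follows from Lemma~\ref{round}.

For part c), work in the frame $(a,S)$. Each cut multiplies $\det(I+Q)$ by $1+D^2n^{-6}$. The form $Q$ is a sum of $2d$ valid forms of rank one, and $2B\subseteq K-K$, so $1+\|Q\|\le nD^2$. If $\lambda$ is the $d$-th largest eigenvalue of $Q$, then
\[
(nD^2)^d(1+\lambda)^d\ge\det(I+Q)\ge(D^2n^{-6})^{2d}.
\]
Thus $\lambda\ge D^2/(2n^{13})$. For $v\in V\cap(K-K)$ we have $\lambda\|v\|^2\le Q[v]\le2dD^2$, and so $\|v\|^2\le4dn^{13}\le n^{14}$.
\end{proof}

\section{The compression procedure}\label{sec-comp}

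This section proves Theorem~\ref{compress}. We work in the given frame and identify $V$ with $\R^d$. The vectors $z\in V$ and $u\in\R^n$ are independent standard Gaussians.

\subsection{The procedure}

For $b\in\R^n$ and a positive definite operator $\Theta$ on $V$, consider the Gaussian point $x=b+\Theta z+u$ and the $d\times d$ matrix
\begin{equation}\label{defF}
F(z,u):=\nabla^2_{zz}\,p(b+\Theta z+u)=\Theta\,\nabla_V^2p(x)\,\Theta .
\end{equation}
Here $\nabla_V$ denotes differentiation along $V$. We first choose $b$ and $\Theta$ so that the mean gradient nearly vanishes and the mean of $F$ is close to the identity. This is a version, with a free center, of the $\ell$-position of Figiel and Tomczak-Jaegermann \cite{FT}.

\begin{lemma}\label{position}
In polynomial time and with $O(dn)$ numbers, one can find $b$ and $\Theta$ with $\|b\|\le2n^2D$ and $\frac12I\preceq\Theta\preceq3n^8I$ such that, with probability at least $1-n^{-2}$,
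\begin{equation}\label{pos}
\|\E\nabla p(x)\|\le\frac1{nD},\qquad\|\E F-I\|\le\frac14 .
\end{equation}
\end{lemma}

\begin{proof}
Let $\mu=\E\,p(b+\Theta z+u)$, and consider the convex function $J(b,\Theta)=\mu-\ln\det\Theta$.

We first locate its minimizer. Jensen's inequality and \eqref{adm} give $\|b\|\le nD\mu$. Let $v$ be a unit eigenvector of $\Theta$ with eigenvalue $\theta$, and put $\beta=\sqrt{2/\pi}$. Conditioning on the sign of $\ip zv$ gives
\[
2\mu\ge p(b+\beta\theta v)+p(b-\beta\theta v).
\]
Both points therefore lie in $2\mu K$, and \eqref{short} yields $\|\Theta\|\le2n^7\mu$. These two bounds show that $J$ has compact level sets. At its minimizer,
\[
\E\nabla p(x)=0,\qquad \operatorname{sym}\E\bigl[\nabla_Vp(x)z^T\bigr]=\Theta^{-1},
\]
where sym denotes the symmetric part. The second equation implies $\Theta\succeq I$, because $p$ is $1$-Lipschitz. By \eqref{euler},
\[
\mu\le1+\E\ip{\nabla p(x)}{b+\Theta z+u}\le1+d+\sqrt n\le n .
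\]
So the minimizer lies in the set $\Omega$ defined by the bounds on $b$ and $\Theta$ in the statement.

On $\Omega$, the diameter and the second moment of the stochastic gradient of $J$ are polynomially bounded. After $T$ steps, the averaged projected stochastic gradient method has expected error at most $n^{O(1)}/\sqrt T$ \cite{NJLS}. It stores $O(n+d^2)$ numbers besides the basis of $V$. The noise $u$ makes $\nabla J$ Lipschitz on $\{\Theta\succeq I/4\}$, with a polynomial constant. Taking a short gradient step therefore shows that
\[
\|\nabla J\|^2\le n^{O(1)}(J-\min J)\quad\text{on }\Omega .
\]
By Markov's inequality, a polynomial $T$ ensures $\|\nabla J\|\le1/(nD)$ with probability at least $1-n^{-2}$.

This gives the first relation in \eqref{pos}. For the second, let $\bar H_V=\E\nabla_V^2p(x)$. Gaussian integration by parts gives
\[
\nabla_\Theta J=\tfrac12(\bar H_V\Theta+\Theta\bar H_V)-\Theta^{-1}.
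\]
In an eigenbasis of $\Theta$, we obtain
$(\E F-I)_{ij}=\frac{2\theta_i\theta_j}{\theta_i+\theta_j}(\nabla_\Theta J)_{ij}$.
Hence $\|\E F-I\|\le3n^8/(nD)\le1/4$.
\end{proof}

\medskip
\noindent{\bf The compression procedure:}
\begin{itemize}
\item[1)] \emph{Position:} compute $(b,\Theta)$ by Lemma~\ref{position}, and let $\Gamma$ be the linear map $(z,u)\mapsto\Theta z+u$.
\item[2)] \emph{Sample:} draw independent standard Gaussian matrices $G_1,G_2\in\R^{(d+n)\times k}$ and independent uniform $\sigma,\sigma'\in[0,1)$. Set $Y_j=\Gamma G_j$ and $R=1+2\|Y_1\|_F+2\|Y_2\|_F$.
\item[3)] \emph{Store:} the record is $(l,a,b,Y_1,Y_2,R,\sigma,\sigma')$, with $b,Y_1,Y_2$ converted to the original coordinates.
\end{itemize}

We next define the form that the record represents. For $w\in\mathcal W:=\{\pm k^{-1/2}\}^k$ and $t\in[0,2\pi]$, let
\begin{equation}\label{curve}
y_w(t):=G_1w\cos t+G_2w\sin t,\qquad x_w(t):=b+Y_1w\cos t+Y_2w\sin t .
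\end{equation}
We would like to average $\nabla^2p(x_w(t))$ over uniform $w$ and $t$. Uniform sampling is not adequate, since the curvature may be concentrated on exponentially short arcs. We sample $t$ according to the curvature instead.

Let $h_w(t):=\ip{\nabla p(x_w(t))}{\dot x_w(t)}+Rt$. Since $\|\ddot x_w\|\le R/2$ and $\|\nabla p\|\le1$,
\begin{equation}\label{hprime}
h_w'(t)\ge\nabla^2p(x_w(t))[\dot x_w(t)]+R/2,\qquad h_w(2\pi)-h_w(0)=2\pi R .
\end{equation}
For $i=1,\dots,N:=n^{32}$, let the first $k$ binary digits of $\sigma+i\sigma'\bmod1$ specify $w_i\in\mathcal W$, and let the remaining digits specify $\tau_i\in[0,1)$. The pairs $(w_i,\tau_i)$ are uniform and pairwise independent. Let $t_i$ solve $h_{w_i}(t)=h_{w_i}(0)+2\pi R\tau_i$, and define
\begin{equation}\label{defA}
\widehat H:=\frac1N\sum_{i=1}^N\frac{R}{h'_{w_i}(t_i)}\,\nabla^2p\bigl(x_{w_i}(t_i)\bigr),\qquad A:=Dn^{-7}\widehat H .
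\end{equation}
Given $G_1,G_2$ and $w_i$, the angle $t_i$ has density $h'_{w_i}/(2\pi R)$. Thus, for every bounded function $\psi$,
\begin{equation}\label{unbiased}
\E\Bigl[\frac{R\,\psi(w_i,t_i)}{h'_{w_i}(t_i)}\Bigm|G_1,G_2\Bigr]=\E_{w,t}\,\psi(w,t),
\end{equation}
where $\E_{w,t}$ denotes the uniform average.

\subsection{Hessians along a random subspace}

For fixed $(w,t)$, the vector $y_w(t)$ is a standard Gaussian in $\R^{d+n}$. Once $G_1$ and $G_2$ are drawn, however, all these vectors lie in a subspace of dimension $2k$. The next result shows that this subspace still reflects the mean Hessian.

\begin{proposition}\label{conc}
Let $q(z,u)$ be a Lipschitz convex function on $\R^d\times\R^n$ with bounded continuous second derivatives, and let $F=\nabla^2_{zz}q$. Suppose that $2\le d\le2^\kappa$ and
\[
\|\nabla_uq\|\le1,\qquad F\preceq2^\kappa I,\qquad \E F\preceq2I .
\]
There is an absolute constant $C_0$ such that, if $k\ge C_0\sqrt d\,\kappa^3$, then
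\[
\E\,\bigl\|\E_{w,t}F(y_w(t))-\E F\bigr\|_F^2\le2^{-10}d .
\]
\end{proposition}

Positivity of $F$ alone would not suffice. The field $zz^T$ has mean $I$, but its average over the subspace has rank at most $2k$, and a truncation of it satisfies the two bounds on $F$. The proof therefore also uses the symmetry of higher derivatives. Our use of hypercontractivity follows the level inequalities of noise sensitivity theory \cite{Tal,BKS}.

We need the following standard facts. We write $g^{=j}$ for the component of degree $j$ in the Hermite expansion of a function $g$ of a standard Gaussian vector.
\begin{itemize}
\item[(G1)] \cite{Jan} For $0\le\rho\le1$, we have $\sum_j\rho^j\|g^{=j}\|_{L^2}^2\le\|g\|_{L^{1+\rho}}^2$.
\item[(G2)] \cite{Jan} If $\|Z\|_F\le1$ and $\kappa\ge1$, then $|z^TZz-\tr Z|=O(\kappa)$ except with probability $4^{-\kappa}$.
\item[(G3)] \cite{Tro} Let $B_j$ be fixed $d_1\times d_2$ matrices with $\|\sum_jB_jB_j^T\|\le s^2$ and $\|\sum_jB_j^TB_j\|\le s^2$. For independent standard Gaussians $\zeta_j$, we have
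$\Pr\{\|\sum_j\zeta_jB_j\|\ge ts\}\le(d_1+d_2)e^{-t^2/2}$.
\end{itemize}

Let $\mathcal T$ be the fourth derivative at $0$ of the smooth function $y\mapsto\E\,q(y+(z,u))$, and let $T$ be its restriction to the $z$-coordinates. Both tensors are symmetric in all four indices. Square brackets denote contraction.

\begin{lemma}\label{fourth}
Under the assumptions of Proposition~\ref{conc}, $\|T\|_F^2=O(d^{3/2}\kappa^2)$.
\end{lemma}

\begin{proof}
Let $v$ be a unit vector and let $\|Z\|_F\le1$. Integration by parts gives
\[
T[v,v,Z]=\E\bigl[F[v]\,(z^TZz-\tr Z)\bigr].
\]
Split this expectation according to the event in (G2). Since $0\le F[v]\le2^\kappa$ and $\E F[v]\le2$, the main part is $O(\kappa)$. The exceptional part is $O(1)$ by the Cauchy--Schwarz inequality. As $T[\cdot,\cdot,Z]$ is a symmetric matrix, there is $\Lambda=O(\kappa)$ such that, for all $Z$ and all unit vectors $v,v'$,
\begin{equation}\label{slice}
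\|T[\cdot,\cdot,Z]\|\le\Lambda\|Z\|_F,\qquad\|T[v,v',\cdot,\cdot]\|_F\le\Lambda .
\end{equation}
The second inequality is the dual form of the first. In particular, $\|T\|_F\le d\Lambda$.

Let $g,g'\in\R^d$ be independent standard Gaussians. Regard $B_j=T[e_j,\cdot,\cdot,\cdot]$ as a $d\times d^2$ matrix. By \eqref{slice},
\[
\sum_j\|B_j^Tv\|^2=\sum_j\|T[e_j,v,\cdot,\cdot]\|_F^2\le d\Lambda^2,\qquad
\sum_j\|B_jZ\|^2=\|T[\cdot,\cdot,Z]\|_F^2\le d\Lambda^2\|Z\|_F^2 .
\]
So (G3) and $d\le2^\kappa$ show that $s:=\|\sum_jg'_jB_j\|=O(\Lambda\sqrt{d\kappa})$, except with probability $16^{-\kappa}/2$.

Now condition on $g'$ and consider $W:=T[g,g',\cdot,\cdot]=\sum_ig_iT[e_i,g',\cdot,\cdot]$. The coefficients of this series are symmetric matrices, and by the symmetry of $T$,
\[
\sum_i\|T[e_i,g',v,\cdot]\|^2=\|T[g',v,\cdot,\cdot]\|_F^2\le s^2 .
\]
A second application of (G3) gives $\|W\|=O(\kappa^2\sqrt d)$ outside an event of total probability $16^{-\kappa}$.

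Finally, put $z=(g+g')/\sqrt2$. Integration by parts gives $\E[g_ig'_jF(z,u)]=\frac12T[e_i,e_j,\cdot,\cdot]$. Since $F\succeq0$,
\[
\|T\|_F^2=2\,\E\ip FW\le2\,\E\bigl[\tr F\,\|W\|\bigr].
\]
The main event contributes $O(d\cdot\kappa^2\sqrt d)$, because $\E\tr F\le2d$. As $\E\|W\|_F^2=\|T\|_F^2\le d^2\Lambda^2$, the exceptional event contributes at most $2d\,2^\kappa\cdot d\Lambda\cdot4^{-\kappa}\le2d\Lambda$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{conc}]
Let $\omega_j=\sum_{\alpha,\beta\le d}\|F_{\alpha\beta}^{=j}\|_{L^2}^2$. The standard Gaussian vectors $y_w(t)$ and $y_{w'}(t')$ have correlation $\rho=\ip w{w'}\cos(t-t')$. For independent uniform $(w,t)$ and $(w',t')$, the variable $\rho$ is symmetric, and
\[
\E\rho^2\le\frac1k,\qquad\E\rho^4\le\frac3{k^2},\qquad
\Pr\{|\rho|>1/\kappa\}\le2e^{-k/(2\kappa^2)} .
\]
The last bound is Hoeffding's inequality. Expanding the square, we obtain
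\begin{equation}\label{var}
\E\,\bigl\|\E_{w,t}F(y_w(t))-\E F\bigr\|_F^2
=\omega_2\,\E\rho^2+\E\sum_{j\ge4,\ j\text{ even}}\rho^j\omega_j .
\end{equation}

We first bound $\omega_2=\frac12\sum_{\alpha,\beta\le d}\sum_{i,j}\mathcal T_{\alpha\beta ij}^2$. For each index $i$, the squares of all entries $\mathcal T_{i\cdot\cdot\cdot}$ sum to $3!\,\|(\partial_iq)^{=3}\|_{L^2}^2$. So the terms in which $i$ or $j$ is a $u$-coordinate contribute at most $6\,\E\|\nabla_uq\|^2\le6$. Lemma~\ref{fourth} handles the other terms, and hence $\omega_2=O(d^{3/2}\kappa^2)$.

For the higher degrees, positivity gives $|F_{\alpha\beta}|\le(F_{\alpha\alpha}+F_{\beta\beta})/2$. Therefore $\E|F_{\alpha\beta}|^{1+1/\kappa}\le2\,\E|F_{\alpha\beta}|\le4$, and (G1) yields
\[
\sum_j\kappa^{-j}\omega_j\le16d^2 .
\]
When $|\rho|\le1/\kappa$, the last sum in \eqref{var} is thus at most $16d^2(\kappa\rho)^4$. In any case it is at most $\E\|F\|_F^2\le d\,4^\kappa$. Altogether, \eqref{var} is bounded by
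\[
O\Bigl(\frac{d^{3/2}\kappa^2}{k}\Bigr)+\frac{48d^2\kappa^4}{k^2}+2d\,4^\kappa e^{-k/(2\kappa^2)} .
\]
This is at most $2^{-10}d$ when $C_0$ is large enough.
\end{proof}

\subsection{Proof of Theorem~\ref{compress}}

The bounds on time and memory follow from Lemma~\ref{position} and the description of the procedure.

\emph{Part a).} The function $p$, the curves $x_w$ and the scalar functions $h_w$ are determined by the record and do not depend on the choice of coordinates. Formula \eqref{defA} therefore holds in the original coordinates as well. We evaluate its terms one at a time by Lemma~\ref{lem-gauge}, finding $t_i$ by bisection on the increasing function $h_{w_i}$.

For the other two parts we condition on \eqref{pos}, which fails with probability at most $n^{-2}$.

\emph{Part b).} By \eqref{unbiased}, $\E\widehat H=\bar H:=\E\nabla^2p(x)$. Fix $v\in K$ and let $\chi=1-\ip{\nabla p(x)}v$. By \eqref{euler}, \eqref{adm} and \eqref{pos}, we have $0\le\chi\le1+nD$ and $\E\chi\le2$. Integrate by parts in $u$, and split the expectation according to whether $|\ip uv|\le n\|v\|$. This gives
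\[
\bar H[v]=-\E\bigl[\chi\ip uv\bigr]\le\|v\|\bigl(2n+(1+nD)e^{-n^2/2}\bigr)\le3n^2D .
\]
It is essential that this bound is linear in $D$, and this is where the choice of $b$ is used. It follows that $\bar H[v]\le12n^2D$ for $v\in K-K$.

By John's theorem, there is a centered ellipsoid $\mathcal E$ with $\mathcal E\subseteq K-K\subseteq\sqrt n\,\mathcal E$. If $v_1,\dots,v_n$ are its semi-axes, then
\[
\E\max_{v\in K-K}\widehat H[v]\le n\sum_{j=1}^n\bar H[v_j]\le12n^4D .
\]
By Markov's inequality, the maximum is at most $12n^6D\le n^7D$ with probability at least $1-n^{-2}$. In that event $A=Dn^{-7}\widehat H$ is valid.

\emph{Part c).} Write $F_{w,t}=F(y_w(t))$, with $F$ as in \eqref{defF}. By Lemma~\ref{lem-gauge} and \eqref{pos}, Proposition~\ref{conc} applies to $q(z,u)=p(b+\Theta z+u)$ with $\kappa=O(L)$. We choose $C_1$ in \eqref{par} accordingly. Then
\begin{equation}\label{e1}
\E\,\|\E_{w,t}F_{w,t}-\E F\|_F\le\sqrt d/32 .
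\end{equation}

To control the sampling error in \eqref{defA}, we discard some terms in the analysis. Call $(w,t)$ \emph{regular} if
\[
\tr F_{w,t}\le n^5\,\nabla^2p(x_w(t))[\dot x_w(t)].
\]
Let $F^\circ_{w,t}$ equal $F_{w,t}$ at regular pairs and $0$ elsewhere. For fixed $(w,t)$, the vector $\dot y_w(t)$ is a standard Gaussian independent of $y_w(t)$. Also
\[
\nabla^2p(x_w)[\dot x_w]=\nabla^2q(y_w)[\dot y_w]\ge\zeta^2\,\tr F_{w,t}/d,
\]
where $\zeta$ is the component of $\dot y_w$ along a leading eigenvector of $\nabla^2q(y_w)$. Given $y_w(t)$, the pair is therefore irregular with probability at most $\Pr\{\zeta^2<d/n^5\}\le n^{-2}$. Consequently
\begin{equation}\label{e2}
\E\,\|\E_{w,t}(F_{w,t}-F^\circ_{w,t})\|_F\le n^{-2}\,\E\tr F\le1 .
\end{equation}

Now let
\[
\widehat F:=\frac1N\sum_{i=1}^N\frac{R}{h'_{w_i}(t_i)}\,F^\circ_{w_i,t_i}.
\]
By \eqref{hprime}, each of the $N$ matrices being averaged has Frobenius norm at most $n^5R$. Given $G_1,G_2$, they are pairwise independent, and by \eqref{unbiased} their mean is $\E_{w,t}F^\circ_{w,t}$. Since $\|\Gamma\|\le3n^8+1$ and $k\le n^4$, we have $\E R\le n^{11}$. Therefore
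\begin{equation}\label{e3}
\E\,\|\widehat F-\E_{w,t}F^\circ_{w,t}\|_F\le n^5\,\E R/\sqrt N\le1 .
\end{equation}

Adding \eqref{e1}--\eqref{e3} gives $\E\|\widehat F-\E F\|_F\le\sqrt d/16$. With probability at least $1/2$, this norm is at most $\sqrt d/8$. Then at most $d/16$ eigenvalues of $\widehat F-\E F$ lie below $-1/2$. By \eqref{pos}, on a subspace of dimension at least $d/2$ we have
\[
\widehat H[\Theta z]\ge\widehat F[z]\ge\tfrac14\|z\|^2\ge\frac{\|\Theta z\|^2}{36n^{16}}\ge n^{-17}\|\Theta z\|^2 .
\]
Since $A=n^{17}\widehat H$, at least $d/2$ eigenvalues of $A$ are at least $1$. This event has probability at least $(1-n^{-2})/2\ge1/3$. \qed

\section{Minimax problems}\label{sec-minimax}

Because $M$ enters Theorem~\ref{main} only logarithmically, a structured nonsmooth problem can be smoothed at little cost. We record one instance.

\begin{corollary}
Let $f=\max_{1\le i\le m}\phi_i$, where $m\ge2$ and each $\phi_i$ is convex, satisfies \eqref{smooth}, and has its own first-order oracle. Let $L'=\lceil\log_2(mnM/\epsilon)\rceil$. With probability at least $2/3$, an $\epsilon$-solution of \eqref{cp} can be found in time $m(nL')^{O(1)}$ with $O(n^{5/3}L'^5)$ bits.
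\end{corollary}

\begin{proof}
Use the entropy smoothing $f_\eta=\eta\ln\sum_ie^{\phi_i/\eta}$ (see \cite{Nes}) with $\eta=\epsilon/(2\ln m)$. Then $0\le f_\eta-f\le\epsilon/2$. With the probability weights $\pi_i\propto e^{\phi_i/\eta}$,
\[
\nabla^2f_\eta=\sum_i\pi_i\nabla^2\phi_i+\eta^{-1}\operatorname{Cov}_\pi(\nabla\phi_i).
\]
The map $x\mapsto\pi$ is $(2M/\eta)$-Lipschitz into $\ell_1$, so $f_\eta$ satisfies \eqref{smooth} with the constant $O(M^3/\eta^2)$. Its oracle is evaluated in two passes over the components with $O(nL')$ bits. Apply Theorem~\ref{main} to $f_\eta$ with accuracy $\epsilon/2$.
\end{proof}

\section{Concluding remarks}\label{sec-end}

We have shown that convex functions with a Lipschitz continuous Hessian can be minimized in polynomial time with $O(n^{5/3}L^5)$ bits. A polynomial method need not hold the shape of the level set in memory. It can hold a short list of subspaces on which the oracle reveals that shape.

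Two questions remain open. The first is whether the exponent $5/3$ can be lowered. It arises from balancing the bundle size $dn$ against the total record size $n^2k/d$. If Proposition~\ref{conc} held with $k=\kappa^{O(1)}$, the same method would need only $n^{3/2}L^{O(1)}$ bits. The second is whether the theorem extends to nonsmooth black-box functions. Such a function has a close smooth approximation, but we do not know how to evaluate that approximation to $O(L)$ digits in polynomial time.

\section*{Appendix: finite precision}

All stored data have magnitude $2^{O(L)}$. We round them to $CL$ binary digits, where $C$ is a large constant. The seeds $\sigma,\sigma'$ receive $k+CL$ digits. Intermediate results carry a larger multiple of $L$ digits. Call an error \emph{negligible} if it is at most $2^{-C'L}$, where $C'$ can be made arbitrarily large by increasing $C$. Such an error stays negligible when multiplied by $2^{O(L)}$, and in particular when summed over polynomially many steps.

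\emph{Gauge.} By the proof of Lemma~\ref{lem-gauge} and convexity, the function $\varphi-l$ along a ray from $a$ has modulus at least $2^{-O(L)}$ times the distance to its zero. Bisection with rounded values therefore computes $\gamma$ with negligible error in $O(L)$ steps. Since $\nabla^2p$ is $2^{O(L)}$-Lipschitz, finite differences with step $2^{-CL}$ give $\nabla p$ and $\nabla^2p$ with negligible error. In Lemma~\ref{round}, we compute $\nabla\gamma$ at a rescaled point of the same ray. If the point is negligibly close to the center, we use $0$ as an approximate subgradient.

\emph{Records.} Couple the finite random data with exact Gaussian and uniform variables. Except with negligible probability, they differ negligibly and give the same $w_i$. The function $h_w$, its derivative, and $\nabla^2p(x_w(t))$ are $2^{O(L)}$-Lipschitz in $t$ and in $(b,Y_1,Y_2,R)$. Moreover $h'_w\ge1/2$. Hence the computed $t_i$, and the computed entries of \eqref{defA}, differ negligibly from their exact values.

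\emph{Frames.} We define $S$ as the symmetric dyadic matrix that the entry-computing subroutine actually returns. The oracle and the subroutine are deterministic, so this is one fixed matrix, and Lemma~\ref{linalg} applies to it exactly. It differs negligibly from a sum of exact forms that includes $4I$. The two therefore agree, as quadratic forms, up to a negligible relative error.

\emph{Iterations.} Lemmas~\ref{descent}, \ref{round} and \ref{position} are proved by summing one-step inequalities. These hold for the computed iterates up to negligible additive terms, so no comparison with an exact trajectory is needed. In Lemma~\ref{descent}, gradients at points outside $K'$ have norm at least $2^{-O(L)}$, so their normalization is stable. A point with a smaller gradient lies in $K'$ and can be returned. In step 4, we need only a subspace on which $Q\succeq D^2/(3n^{13})$, and an approximate eigendecomposition supplies one.

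It follows that the inclusions $B\subseteq K$ and $2B\subseteq K$ hold with negligibly smaller radii. The stopping test is likewise exact up to a negligible error, which is absorbed by the margin between $3\epsilon/4$ and $\epsilon$. The remaining numerical estimates have constant-factor slack and are unaffected.

\end{document}
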